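\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\Capa}{\operatorname{Cap}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{\textbf{Polar sets and range of the most visited site of Brownian motion on the line}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We consider the set of all points that are, at some time, a most visited site of a linear Brownian motion. We prove that this set meets a Borel set $K$ with positive probability if and only if $K$ has positive capacity for the kernel $1/(r\log^3(1/r))$. In particular, every set of Hausdorff dimension less than one is polar for the most visited site, but some Lebesgue null sets are not. We also give an integral test for the capacities of the random set itself, which turns out to be uncountable and of Hausdorff dimension zero. For Brownian motion, this settles the polarity problem studied by N. Eisenbaum and D. Khoshnevisan [Stochastic Process. Appl. 101 (2002) 241--256], who proved that singletons are polar.
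\end{abstract}

\section{Introduction}\label{s1}

This paper is about the places where the local time of a linear Brownian motion can attain its maximum. Let $B=\{B_t\}_{t\ge0}$ be a standard Brownian motion on $\RR$ started from $0$, and let $L(t,x)$ be the jointly continuous density of its occupation measure up to time $t$. For $t>0$, the elements of
\[
\cV(t):=\Big\{x\in\RR:\ L(t,x)=\sup_{y\in\RR}L(t,y)\Big\}
\]
are called the {\it most visited sites}, or favourite points, at time $t$.

This notion was introduced by Erd\H os and R\'ev\'esz \cite{er} and by Bass and Griffin \cite{bg}; see Shi and T\'oth \cite{st} for a survey. Bass and Griffin discovered that the most visited site is transient. Its rate of escape was studied by Lifshits and Shi \cite{ls} and by Bass \cite{b}: for $V(t)\in\cV(t)$, the lower limit of $|V(t)|(\log t)^\gamma/\sqrt t$ as $t\to\infty$ is $0$ if $\gamma\le1$ and $\infty$ if $\gamma>1$. On the local side, Leuridan \cite{le} proved that the most visited site has locally bounded variation, that it moves only by jumps, and that its jumps are not isolated. It is thus far from clear which points it goes through. To discuss this question, we need a definition.

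\begin{definition}
We call $\cR:=\bigcup_{t>0}\cV(t)$ the range of the most visited site. A Borel set $K\subseteq\RR$ is called polar if $\PP(\cR\cap K\ne\emptyset)=0$.
\end{definition}

The following theorem was obtained for a large class of recurrent symmetric Markov processes. We quote only the Brownian case.

\medskip
\noindent{\bf Theorem A} (Eisenbaum and Khoshnevisan \cite{ek}). {\it Every singleton is polar.}
\medskip

It follows that countable sets are polar and, by Fubini's theorem, that $\cR$ has Lebesgue measure zero. In the other direction, Brownian scaling shows that a set of positive Lebesgue measure is not polar. To our knowledge, no criterion was available between these two extremes, so that Theorem A leaves the following problem.

\medskip
\noindent{\bf Open Problem.} Which sets are polar for the most visited site, and how large is its range?
\medskip

Our purpose is to answer both questions. The answers are expressed by capacities.

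\begin{definition}
A kernel is a continuous nonincreasing function $g:(0,\infty)\to(0,\infty)$ with $g(0):=g(0+)=\infty$. The energy of a probability measure $\mu$ and the capacity of a Borel set $K$ are
\[
I_g(\mu):=\iint g(|x-y|)\mu(dx)\mu(dy),\qquad \Capa_g(K):=\Big(\inf_{\mu(K)=1}I_g(\mu)\Big)^{-1}.
\]
We denote by $\kappa$ the kernel given by
\begin{equation}\label{kap}
\kappa(r)=\frac1{r\log^3(1/r)}\ \text{ for }0<r\le e^{-3},\qquad \kappa(r)=\kappa(e^{-3})\ \text{ for }r>e^{-3}.
\end{equation}
\end{definition}

Our main result characterizes the polar sets.

\begin{theorem}\label{main}
Let $\kappa$ be as in \eqref{kap}. A Borel set $K\subseteq\RR$ is polar if and only if $\Capa_\kappa(K)=0$.
\end{theorem}

The criterion is easily translated into Hausdorff measures. For $\gamma>0$ and small $r$, put $\varphi_\gamma(r)=r\log^\gamma(1/r)$, and write $\cH^\varphi$ for the Hausdorff measure with gauge $\varphi$.

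\begin{corollary}\label{cor1}
{\rm(i)} A Borel set $K$ with $\cH^{\varphi_2}(K)<\infty$ is polar. In particular, so is every Borel set of Hausdorff dimension less than $1$.

{\rm(ii)} A compact set $K$ with $\cH^{\varphi_\gamma}(K)>0$ for some $\gamma<2$ is not polar.

{\rm(iii)} For $\gamma>0$, let $K_\gamma\subset[0,1]$ be the central Cantor set whose $n$th stage consists of $2^n$ intervals of length $2^{-n}(n+1)^{-\gamma}$. Then $K_\gamma$ has Lebesgue measure zero, and it is polar if and only if $\gamma\ge2$.
\end{corollary}

We turn to the size of the range. It is described by an exact integral test.

\begin{theorem}\label{size}
Let $g$ be a kernel. If
\begin{equation}\label{test}
\int_0^{1/2}\frac{g(r)}{r\log^3(1/r)}\,dr<\infty,
\end{equation}
then $\Capa_g(\cR)>0$ almost surely. Otherwise, $\Capa_g(\cR)=0$ almost surely.
\end{theorem}

\begin{corollary}\label{cor2}
Let $\psi_\alpha(r)=\log^{-\alpha}(1/r)$. Almost surely, $\cH^{\psi_\alpha}(\cR)=\infty$ for $0<\alpha<2$ and $\cH^{\psi_\alpha}(\cR)=0$ for $\alpha>2$. In particular, $\cR$ is uncountable and has Hausdorff dimension zero.
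\end{corollary}

\begin{remark}
The most visited site is not itself a process to which Markov potential theory applies. We first use the white noise by which A\"id\'ekon, Hu and Shi \cite{ahs} represent the Ray--Knight theorems to replace the local times by a Brownian sheet, that is, by the Ornstein--Uhlenbeck process on Wiener space. Under this dynamics, the location of the maximum stays in an interval of length $r$ for a time of order $\log^{-2}(1/r)$, and $\kappa$ is, up to a constant, the derivative of this function. Sets of positive capacity are handled by the second moment method. The main difficulty is the converse, because a path has many competing maxima at exceptional times, and we cannot afford to lose any unbounded factor. We overcome it in Lemma \ref{cone} by a test function built from the projection onto a Weyl chamber. Theorem \ref{size} is then deduced from Theorem \ref{main} by the intersection method of Peres \cite{pe}.
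\end{remark}

\noindent{\bf Outline of the paper.} Section \ref{s2} collects some facts on energies and proves two Gaussian estimates. In Section \ref{s3}, we approximate the increments of the local times by those of a Brownian sheet. The sets that contain peaks of the sheet are determined in Section \ref{s4}. Theorem \ref{main} and Corollary \ref{cor1} are proved in Section \ref{s5}, and Theorem \ref{size} and Corollary \ref{cor2} in Section \ref{s6}.

\medskip
\noindent{\it Notations:} We put $\ve_k=2^{-2^k}$ for $k\ge0$, so that $\ve_{k+1}=\ve_k^2$. The letter $c$ stands for a positive finite absolute constant, not necessarily the same at each occurrence, and $a\asymp b$ means $a/c\le b\le ca$. We write $\hat\mu(\zeta)=\int e^{i\zeta x}\mu(dx)$. Probability spaces are complete. For the classical facts on Brownian motion used without comment, see \cite{mp,ry}.

\section{Auxiliary results}\label{s2}

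This section contains the estimates that do not involve local times.

\subsection{Energies}

For a compactly supported probability measure $\mu$ on $\RR$ and $r>0$, set
\[
J_\mu(r):=r^{-1}(\mu\otimes\mu)\{(x,y):|x-y|\le r\}.
\]

\begin{lemma}\label{en}
{\rm(i)} $J_\mu(R)\le5J_\mu(r)$ for $0<r\le R$.

{\rm(ii)} $I_\kappa(\mu)<\infty$ if and only if $\sum_k4^{-k}J_\mu(\ve_k)<\infty$.

{\rm(iii)} If $I_\kappa(\mu)<\infty$, then $\int_\RR|\hat\mu(\zeta)|^2\log^{-2}(2+|\zeta|)\,d\zeta<\infty$.
\end{lemma}

\begin{proof}
With $\mu_i=\mu([ir,(i+1)r))$, we have
\[
RJ_\mu(R)\le\sum_{|i-j|\le\lceil R/r\rceil}\mu_i\mu_j\le\frac{5R}r\sum_i\mu_i^2\le5RJ_\mu(r),
\]
which is (i). Since $-\kappa'(r)\asymp\kappa(r)/r$ for $r\le e^{-4}$, Fubini's theorem shows that $I_\kappa(\mu)$ is finite if and only if $\int_0^{e^{-4}}J_\mu(r)\kappa(r)dr$ is finite. As $\int_{\ve_{k+1}}^{\ve_k}\kappa(r)dr\asymp4^{-k}$, (ii) follows from (i). Finally,
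\[
J_\mu(r)\ge\frac1r\iint\Big(1-\frac{|x-y|}r\Big)^+\mu(dx)\mu(dy)=\frac1{2\pi}\int|\hat\mu(\zeta)|^2\Big(\frac{\sin(r\zeta/2)}{r\zeta/2}\Big)^2d\zeta .
\]
Hence $\int_{|\zeta|\le1/r}|\hat\mu|^2\le cJ_\mu(r)$. The part of the integral in (iii) over $\ve_{k-1}^{-1}<|\zeta|\le\ve_k^{-1}$ is thus at most $c4^{-k}J_\mu(\ve_k)$, and (iii) follows from (ii).
\end{proof}

We also need a dual description of the sets of zero capacity.

\begin{lemma}\label{dual}
Let $K\ne\emptyset$ be compact with $\Capa_\kappa(K)=0$, and fix $k_0\ge2$ and $\eta>0$. There exist $k_1\ge k_0$ and functions $f_k:\ve_k^2\mathbb Z\to[0,\infty)$, $k_0\le k\le k_1$, such that
\begin{equation}\label{d1}
\sum_{k=k_0}^{k_1}4^k\ve_k^2\sum_zf_k(z)^2\le\eta
\end{equation}
and, whenever $x\in K$ and the points $z_k\in\ve_k^2\mathbb Z$ satisfy $|z_k-x|\le\ve_k$,
\begin{equation}\label{d2}
\sum_{k=k_0}^{k_1}f_k(z_k)\ge1.
\end{equation}
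\end{lemma}

\begin{proof}
Consider the bounded continuous function
\[
\theta(u)=\sum_{k=k_0}^{k_1}4^{-k}\ve_k^{-1}(2-|u|/\ve_k)^+ .
\]
Let $\mu$ minimize $\iint\theta(x-y)\mu(dx)\mu(dy)$ among the probability measures on $K$, and let $e(k_1)>0$ be the minimum. Then $e(k_1)\ge\sum_{k=k_0}^{k_1}4^{-k}J_\mu(\ve_k)$. Moreover, $e(k_1)\uparrow\infty$ as $k_1\to\infty$. Indeed, $\theta$ increases with $k_1$, so otherwise a weak limit point of the minimizers would have finite $\kappa$-energy by Lemma \ref{en}(ii).

For $x\in K$, differentiating the energy of $(1-s)\mu+s\delta_x$ at $s=0$ gives $\int\theta(x-y)\mu(dy)\ge e(k_1)$. Therefore \eqref{d2} holds for
\[
f_k(z)=\frac{2\cdot4^{-k}}{\ve_k\,e(k_1)}\,\mu([z-3\ve_k,z+3\ve_k]).
\]
By Lemma \ref{en}(i),
\[
\ve_k^2\sum_z\mu([z-3\ve_k,z+3\ve_k])^2\le7\ve_k\cdot6\ve_kJ_\mu(6\ve_k)\le c\,\ve_k^2J_\mu(\ve_k).
\]
So the left side of \eqref{d1} is at most $c/e(k_1)$, and it remains to take $k_1$ large.
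\end{proof}

\subsection{Maxima of two correlated Brownian motions}

\begin{lemma}\label{two}
Let $0<h\le1$, and let $(X,X')$ be a two-dimensional Brownian motion whose components are standard and have correlation $e^{-h/2}$. If $v$ and $v'$ are the locations of the maxima of $X$ and $X'$ on $[0,1]$, then
\[
\PP(|v-v'|\le r)\le c\,r^{\sqrt h/5},\qquad0<r\le1.
\]
\end{lemma}

\begin{proof}
Write $e^{-h/2}=\cos a$. Then $\sqrt{h/2}\le\sin a\le a<\pi/3$, so $p:=\pi/(\pi-a)$ satisfies $1+\sqrt h/5\le p\le3/2$. We claim that
\begin{equation}\label{wedge}
\PP\Big(\max_{[0,s]}X\le b,\ \max_{[0,s]}X'\le b\Big)\le c\,(b/\sqrt s)^p,\qquad b,s>0.
\end{equation}
This is classical, but we need $c$ to be independent of $h$, so we give the argument.

Realize $X$ and $X'$ as the projections of a standard planar Brownian motion on two unit vectors at angle $a$. The event in \eqref{wedge} says that up to time $s$, this motion stays in a wedge of opening $\pi-a$. It starts on the bisector, at distance $d\le2b$ from the apex. Let $\tau$ be the exit time from the wedge, and let $\sigma(R)$ be the first time at which the distance to the apex is at least $R$. By the conformal map $z\mapsto z^p$, we have $\PP(\sigma(R)<\tau)=\frac4\pi\arctan((d/R)^p)$ for $R>d$. Hence $\PP(\sigma(R)<\tau)\le c(d/R)^p$ for all $R>0$.

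Put $R_j=2^{-j}\sqrt s$ and suppose that $\tau>s$. Either $\sigma(R_0)<\tau$, or there is a largest $j\ge0$ with $\sigma(R_j)>s/(j+1)$. In the second case, $\sigma(R_{j+1})<\tau$ and $\sigma(R_j)-\sigma(R_{j+1})\ge s/(j+2)^2$. By the strong Markov property and the exponential tail of the exit time from a disc, this has probability at most
\[
c\,(2^{j+1}d/\sqrt s)^p\exp\big(-4^j/(c(j+2)^2)\big).
\]
Summing over $j$, we get \eqref{wedge}.

To prove the lemma, we may assume $r=1/n$ with $n\ge2$. If $|v-v'|\le r$, then both points lie in $I_i=[ir,(i+2)r]$ for some $0\le i\le n-2$. Let $b$ be the larger of the oscillations of $X$ and $X'$ on $I_i$. If $v,v'\in I_i$, then the increments of $X$ and $X'$, taken forward from $(i+2)r$ and backward from $ir$, stay below $b$. These two pieces of path and $b$ are independent, and $\EE(b/\sqrt r)^3\le c$. Thus \eqref{wedge} yields
\[
\PP(|v-v'|\le r)\le c\sum_{i=0}^{n-2}(i+1)^{-p/2}(n-i-1)^{-p/2}\le c\,n^{1-p},
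\]
where we used $p/2\le3/4$.
\end{proof}

\subsection{A test function for Gaussian walks below a boundary}

The next lemma is the key to the proof that sets of zero capacity are polar. Notice that \eqref{c2} holds for every path below the boundary, however often it comes close to it.

\begin{lemma}\label{cone}
Let $n\ge2$ and $m\in[n/4,n]$ be integers, let $0<\delta<1$ satisfy $\sqrt\delta\log n\le2$, and let $\xi$ be a standard Gaussian vector in $\RR^m$. There is a bounded Borel function $\Phi:\RR^m\to[0,\infty)$ such that
\begin{equation}\label{c1}
\EE\,\Phi(\xi)^2\le c/\sqrt n
\end{equation}
and
\begin{equation}\label{c2}
\EE\,\Phi\big(\sqrt{1-\delta}\,u+\sqrt\delta\,\xi\big)\ge1
\end{equation}
for every $u\in\RR^m$ with $u_1+\dots+u_i\le H_i:=n^{-1/6}i^{2/3}$, $1\le i\le m$.
\end{lemma}

\begin{proof}
The convex cones
\[
C=\{u:\ u_1+\dots+u_i\le0,\ 1\le i\le m\},\qquad D=\{u:\ u_1\ge\dots\ge u_m\ge0\}
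\]
are polar to each other. Let $\Pi$ be the nearest point projection onto $D$, let $Q(u)=|\Pi u|^2$, and let $N(u)$ be the dimension of the face of $D$ whose relative interior contains $\Pi u$. By Moreau's decomposition,
\[
Q(u)=\langle\Pi u,u\rangle=\operatorname{dist}(u,C)^2,
\]
so $Q$ is convex and vanishes on $C$. The map $\Pi$ is Lipschitz, and near almost every point it is the orthogonal projection onto the span of a face. Hence $\operatorname{div}\Pi=N$ almost everywhere, a fact used in statistics by Meyer and Woodroofe \cite{mw}.

We need two known results. First, given $N(\xi)=j$, the variable $Q(\xi)$ has the chi-square distribution with $j$ degrees of freedom; this is true for any polyhedral cone, see McCoy and Tropp \cite{mt}. Second, $D$ is a Weyl chamber of type $B_m$, for which
\[
\EE\,z^{N(\xi)}=\prod_{i=1}^m\frac{z+2i-1}{2i},
\]
see Klivans and Swartz \cite{ks} and Kabluchko, Vysotsky and Zaporozhets \cite{kvz}. In particular, $q_m:=\PP(\xi\in C)=\prod_{i=1}^m\frac{2i-1}{2i}\asymp(m+1)^{-1/2}$. Taking $z=e^4(1+4/\delta)^{-1/2}\le e^4\sqrt\delta$, we obtain
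\begin{equation}\label{gen}
\EE\,e^{4N(\xi)-2Q(\xi)/\delta}=q_m\prod_{i=1}^m\Big(1+\frac z{2i-1}\Big)\le q_me^{z(1+\log m)}\le c\,q_m.
\end{equation}

Let $h_i=H_i-H_{i-1}$, with $H_0=0$. Then $0\le h_i\le n^{-1/6}i^{-1/3}$, so the vector $h=(h_1,\dots,h_m)$ satisfies $|h|^2\le3$. Define
\[
\Phi(u)=\exp\big(N(u-h)-Q(u-h)/\delta\big).
\]

We first prove \eqref{c2}. For $u$ as in the statement, $w=\sqrt{1-\delta}\,u-h$ belongs to $C$. Put $Y=w+\sqrt\delta\,\xi$. Since $\langle\Pi Y,w\rangle\le0$, Gaussian integration by parts gives
\[
\EE\,Q(Y)=\EE\langle\Pi Y,Y\rangle\le\sqrt\delta\,\EE\langle\Pi Y,\xi\rangle=\delta\,\EE\,N(Y).
\]
Now \eqref{c2} follows from Jensen's inequality.

Next we prove \eqref{c1}. For $s\in\RR$, set
\[
\Lambda(s)=\EE\,e^{-2Q(\xi-sh)/\delta}=\EE\,e^{-2Q(\xi)/\delta-s\langle h,\xi\rangle-s^2|h|^2/2}.
\]
The same change of variable, the Cauchy--Schwarz inequality and \eqref{gen} show that
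\begin{equation}\label{cs}
\EE\,\Phi(\xi)^2=\EE\,e^{2N(\xi)-2Q(\xi)/\delta-\langle h,\xi\rangle-|h|^2/2}\le c\sqrt{q_m\Lambda(2)}.
\end{equation}
By Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{pr}, $\Lambda$ is log-concave. Together with \eqref{gen}, this gives
\begin{equation}\label{lc}
\Lambda(2)\Lambda(-2)\le\Lambda(0)^2\le c\,q_m^2.
\end{equation}
On the other hand, restricting the expectation to $\{\xi\in C\}$ and using Jensen's inequality, we have
\begin{equation}\label{low}
\Lambda(-2)\ge q_m\exp\big(2\,\EE[\langle h,\xi\rangle\mid\xi\in C]-6\big).
\end{equation}
To estimate the conditional expectation, let $S_j=\xi_1+\dots+\xi_j$ and differentiate the identity
\[
\EE\big[e^{-s\langle h,\xi\rangle-s^2|h|^2/2};\ \xi\in C\big]=\PP(S_j\le sH_j,\ 1\le j\le m)
\]
at $s=0$. By cyclic symmetry, a Gaussian bridge with $j$ steps is nonpositive with probability $1/j$. Thus, with $q_0=1$,
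\begin{align*}
-\EE[\langle h,\xi\rangle;\ \xi\in C]&=\sum_{j=1}^m\frac{H_j}{\sqrt{2\pi j}}\,\PP(\xi\in C\mid S_j=0)=\sum_{j=1}^m\frac{H_j\,q_{m-j}}{j\sqrt{2\pi j}}\\
&\le c\,n^{-1/6}\sum_{j=1}^mj^{-5/6}(m-j+1)^{-1/2}\le c\,q_m.
\end{align*}
So $\Lambda(-2)\ge q_m/c$ by \eqref{low}, and $\Lambda(2)\le cq_m$ by \eqref{lc}. Substituting this into \eqref{cs}, we get \eqref{c1}.
\end{proof}

\section{Local times represented by a Brownian sheet}\label{s3}

Following A\"id\'ekon, Hu and Shi \cite{ahs}, for $f\in L^2(\RR_+\times\RR)$ we consider the stochastic integral $\int_0^\infty f(L(s,B_s),B_s)dB_s$. Almost surely $L(\infty,x)=\infty$ for all $x$. By the occupation time formula, the total quadratic variation of the integral is therefore the constant $\|f\|_2^2$. Hence these integrals form a white noise. Let $W(\ell,x)$, $\ell\ge0$, $x\in\RR$, be the associated Brownian sheet, that is, the continuous process with $W(\ell,0)=0$ and
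\[
W(\ell,y)-W(\ell,x)=\int_0^\infty1_{\{x<B_s\le y,\ L(s,B_s)\le\ell\}}\,dB_s,\qquad x<y.
\]
We need an approximation that holds at all times and all sites simultaneously.

\begin{proposition}\label{approx}
Almost surely, for all $t\ge0$ and $x\in\RR$, with $\ell=L(t,x)$,
\[
L(t,y)-L(t,x)=2\big(W(\ell,y)-W(\ell,x)\big)+O(|y-x|^{0.73})\quad\text{as }y\to x.
\]
\end{proposition}

\begin{proof}
For $I=(a,b]$, write $L(t,I)=L(t,b)-L(t,a)$ and $W(\ell,I)=W(\ell,b)-W(\ell,a)$. Fix an integer $R$. It is enough to treat the case where $t$, $|x|$ and $\ell$ are at most $R$.

Let $I=(a,b]\subseteq[-R-1,R+1]$ be a dyadic interval of length $r\le1$, and let $\lambda\in r\mathbb Z\cap[0,R+1]$. Consider the martingales
\[
M^+_t=\int_0^t1_{\{B_s\in I,\ L(s,B_s)>\lambda\}}dB_s,\qquad M^-_t=\int_0^t1_{\{B_s\in I,\ L(s,B_s)\le\lambda\}}dB_s.
\]
Tanaka's formula gives $|L(t,I)-2M^+_t-2M^-_t|\le2r$. As $M^-_\infty=W(\lambda,I)$, we have
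\begin{equation}\label{tan}
|L(t,I)-2W(\lambda,I)|\le2r+2|M^+_t|+2|M^-_\infty-M^-_t|,\qquad t\ge0.
\end{equation}
By the occupation time formula, $\langle M^-\rangle_\infty=\lambda r$ and
\[
\langle M^+\rangle_t=\int_I(L(t,z)-\lambda)^+dz,\qquad\lambda r-\langle M^-\rangle_t=\int_I(\lambda-L(t,z))^+dz.
\]
Write $M_t^\pm=\beta^\pm(\langle M^\pm\rangle_t)$, where $\beta^\pm$ are Brownian motions, possibly on an enlarged space. Outside an event of probability at most $c\exp(-r^{-0.02}/2)$,
\[
\sup_{u\le r^{1.48}}|\beta^+(u)|\le r^{0.73},\qquad\sup_{u\le r^{1.48}\wedge\lambda r}|\beta^-(\lambda r)-\beta^-(\lambda r-u)|\le r^{0.73}.
\]
There are $O(r^{-2})$ pairs $(I,\lambda)$ with $|I|=r$. By \eqref{tan} and the Borel--Cantelli lemma, almost surely, for all small $r$, all such pairs and all $t\ge0$,
\begin{equation}\label{imp}
\sup_{z\in I}|L(t,z)-\lambda|\le r^{0.48}\quad\Longrightarrow\quad|L(t,I)-2W(\lambda,I)|\le6r^{0.73}.
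\end{equation}

We now use two continuity properties. Almost surely, there is a finite $\Theta$ such that for the parameters under consideration,
\[
|L(t,z)-L(t,z')|\le\Theta|z-z'|^{0.49},\qquad|W(\lambda,I)-W(\ell,I)|\le\Theta\big(|\lambda-\ell|\,|I|\big)^{0.49};
\]
see \cite[Chapter VI]{ry} and Orey and Pruitt \cite{op}, respectively. Let $d=|y-x|$ be small, and let $I=(a,b]$ be a dyadic interval of length $r$ lying between $x$ and $y$. For $\lambda=r\lfloor L(t,a)/r\rfloor$, the hypothesis of \eqref{imp} is satisfied and $|\lambda-\ell|=O(d^{0.49})$. Thus
\[
L(t,I)-2W(\ell,I)=O\big(r^{0.73}+d^{0.24}r^{0.49}\big),
\]
uniformly in $I$. Up to its endpoints, the interval between $x$ and $y$ is a disjoint union of dyadic intervals of length at most $d$, with at most two of each length. Summing over them completes the proof.
\end{proof}

\section{Peaks of the Brownian sheet}\label{s4}

The error in Proposition \ref{approx} might create or destroy a local maximum. We therefore work with two notions that it does not affect.

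\begin{definition}
We call $x$ a weak peak of a function $w$ if
\[
\limsup_{y\to x}\frac{w(y)-w(x)}{|y-x|^{2/3}}\le0,
\]
and a strong peak if this upper limit is strictly negative.
\end{definition}

Every strong peak is a local maximum, and every local maximum is a weak peak. In this section we prove the following.

\begin{proposition}\label{peak}
Let $K\subset\RR$ be compact.

{\rm(i)} If $\Capa_\kappa(K)=0$, then almost surely there is no $\ell>0$ for which $W(\ell,\cdot)$ has a weak peak in $K$.

{\rm(ii)} If $\Capa_\kappa(K)>0$, then with positive probability there is an $\ell>0$ for which $W(\ell,\cdot)$ has a strong peak in $K$.
\end{proposition}

Both parts use the Ornstein--Uhlenbeck process $U_t(x)=e^{-t/2}W(e^t,x)$. It is a stationary reversible Markov process in $t\in\RR$, with semigroup
\[
P_tF(w)=\EE\,F\big(e^{-t/2}w+\sqrt{1-e^{-t}}\,U_0\big).
\]
Moreover, for $j,a\in\RR$ and $r>0$,
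\begin{equation}\label{inv}
\big\{r^{-1/2}\big(U_{j+t}(a+ry)-U_{j+t}(a)\big)\big\}_{t,y}\quad\text{has the same law as}\quad\{U_t(y)\}_{t,y}.
\end{equation}

\subsection{Zero capacity--Proof of Proposition \ref{peak}(i)}

\begin{proof}
We may assume $K\subseteq[1/3,2/3]$ and show only that the event
\[
E=\big\{\exists\,t\in[0,1],\ x\in K:\ U_t(y)-U_t(x)\le\tfrac12|y-x|^{2/3}\text{ for all }y\in[0,1]\big\}
\]
has probability zero. Indeed, let $x$ be a weak peak of $W(\ell,\cdot)$. Take $j=\lfloor\log\ell\rfloor$ and a sufficiently short interval $[a,a+r]$ with rational endpoints whose middle third contains $x$. Then the process in \eqref{inv} satisfies the inequality defining $E$ at the point $(x-a)/r$. There are countably many choices of $(j,a,r)$, and affine maps preserve zero capacity.

Fix $k_0\ge2$ and $\eta>0$, and take $k_1$ and $f_k$ from Lemma \ref{dual}. For $k_0\le k\le k_1$, put
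\[
n=\ve_k^{-2},\qquad t_k=4^{-k},\qquad\delta=1-e^{-t_k},\qquad\mathbb G_k=n^{-1}\mathbb Z\cap[0,1].
\]
Then $\sqrt\delta\log n\le2\log2$. For $z\in\mathbb G_k\cap[1/4,3/4]$ and a path $w$ on $[0,1]$, consider the two vectors with coordinates
\[
\sqrt n\,\big(w(z\pm i/n)-w(z\pm(i-1)/n)\big),
\]
of dimensions $n(1-z)$ and $nz$. For $w=U_0$ they are independent standard Gaussian vectors. Apply to each of them the corresponding function of Lemma \ref{cone}, and let $\Phi_{k,z}(w)$ be the product of the two values. Then $\EE\,\Phi_{k,z}(U_0)^2\le c\ve_k^2$, and $P_{t_k}\Phi_{k,z}(w)\ge1$ whenever
\begin{equation}\label{grid}
w(y)-w(z)\le|y-z|^{2/3}\quad\text{for all }y\in\mathbb G_k.
\end{equation}
Define
\[
F_k=\max_{z\in\mathbb G_k\cap[1/4,3/4]}f_k(z)\Phi_{k,z},\qquad G=\sum_{k=k_0}^{k_1}P_{t_k}F_k.
\]
With $\|\cdot\|$ denoting the $L^2$ norm for the law of $U_0$, \eqref{d1} gives
\begin{equation}\label{fk}
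\sum_kt_k^{-1}\|F_k\|^2\le c\eta.
\end{equation}

We claim that
\begin{equation}\label{maxi}
\EE\sup_{0\le t\le1}G(U_t)^2\le c\eta.
\end{equation}
All the functions involved depend only on the increments along $\mathbb G_{k_1}$, and these form a finite-dimensional Ornstein--Uhlenbeck process. Let $-\mathcal A$ be its generator, and let $\pi_\lambda$ be the projection onto the eigenspace of $\mathcal A$ with eigenvalue $\lambda\ge0$. By the Cauchy--Schwarz inequality,
\[
(1+\lambda)\|\pi_\lambda G\|^2\le\Big(\sum_k(1+\lambda)t_ke^{-2\lambda t_k}\Big)\sum_kt_k^{-1}\|\pi_\lambda F_k\|^2.
\]
The first factor on the right is bounded uniformly in $\lambda$, because $t_k=4^{-k}$. Summing over $\lambda$ and using \eqref{fk}, we get $\langle G,(1+\mathcal A)G\rangle\le c\eta$.

The function $G$ is smooth with bounded derivatives. Apply It\^o's formula to $G(U_t)$ and to $G(U_{1-t})$, as in Lyons and Zheng \cite{lz}. By reversibility the drift terms cancel, and
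\[
2\big(G(U_t)-G(U_0)\big)=M_t-\widetilde M_1+\widetilde M_{1-t},
\]
where $M$ and $\widetilde M$ are martingales with $\EE M_1^2=\EE\widetilde M_1^2=2\langle G,\mathcal AG\rangle$. Doob's inequality now yields \eqref{maxi}.

It remains to see that $G(U_t)$ is large on $E$. Let $\Omega(k_0)$ be the event that $|U_t(y)-U_t(y')|\le\frac14|y-y'|^{1/3}$ for all $t,y,y'\in[0,1]$ with $|y-y'|\le\ve_{k_0}^2$. By the H\"older continuity of $U$, we have $\PP(\Omega(k_0))\to1$ as $k_0\to\infty$.

On $E\cap\Omega(k_0)$, take $t$ and $x$ as in the definition of $E$, put $w=U_t$, and let $z_k$ maximize $w(z)-|z-x|^{2/3}$ over $z\in\mathbb G_k$. Since $u\mapsto u^{2/3}$ is subadditive, \eqref{grid} holds with $z=z_k$. Comparing $z_k$ with the grid point nearest to $x$, we find
\[
w(x)-\tfrac12|z_k-x|^{2/3}\ge w(z_k)-|z_k-x|^{2/3}\ge w(x)-\tfrac14\ve_k^{2/3}-\ve_k^{4/3}.
\]
As $\ve_k\le1/16$, this implies $|z_k-x|\le\ve_k$ and $z_k\in[1/4,3/4]$. Hence $G(w)\ge\sum_kf_k(z_k)\ge1$ by \eqref{d2}. From \eqref{maxi} we conclude that $\PP(E\cap\Omega(k_0))\le c\eta$. Letting $\eta\to0$ and then $k_0\to\infty$, we obtain $\PP(E)=0$.
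\end{proof}

\subsection{Positive capacity--Proof of Proposition \ref{peak}(ii)}

\begin{proof}
Passing to a subset and using \eqref{inv}, we may assume that $K\subseteq[0,1]$ carries a probability measure $\mu$ with $I_\kappa(\mu)<\infty$. We follow the maximum of $U_t$ in a random window. Let $A$ and $T$ be uniform on $[-3,2]$ and $[1,2]$, respectively, with $A$, $T$ and $U$ independent. Set
\[
\widetilde U_t(y)=T^{-1/2}\big(U_t(A+Ty)-U_t(A)\big).
\]
By \eqref{inv}, $\widetilde U$ has the law of $U$ and is independent of $(A,T)$. Let $v_t$ be the leftmost location of the maximum of $\widetilde U_t$ on $[0,1]$, and for $\eta>0$ let
\[
\Gamma_t=\big\{v_t\in[\eta,1-\eta],\ \widetilde U_t(y)\le\widetilde U_t(v_t)-|y-v_t|^{2/3}\text{ for }|y-v_t|\le\eta\big\}.
\]
Seen from its maximum, a Brownian path consists of two rescaled meanders \cite{de}. The law of the meander is absolutely continuous with respect to that of a three-dimensional Bessel process $\varrho$ started from $0$ \cite{im}, and $\varrho(s)/s^{2/3}\to\infty$ almost surely as $s\to0$. So we can fix $\eta$ such that $\PP(\Gamma_t)=\PP(\Gamma_0)\ge1/2$.

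For $0<\ve<1$, let $f$ be the convolution of $\mu$ with a continuous probability density supported by $[-\ve,\ve]$, and put
\[
Z=\int_0^1f(A+Tv_t)1_{\Gamma_t}\,dt.
\]
Since $f$ vanishes outside $[-1,2]$ and $0\le Tv_t\le2$, integration in $A$ gives $\EE Z\ge1/10$ and
\begin{align*}
\EE Z^2&\le\frac15\int_0^1\!\!\int_0^1\EE\int_\RR f(a+Tv_s)f(a+Tv_t)\,da\,ds\,dt\\
&=\frac1{10\pi}\int_\RR|\hat f(\zeta)|^2\int_0^1\!\!\int_0^1\EE\,e^{i\zeta T(v_t-v_s)}\,ds\,dt\,d\zeta.
\end{align*}
We have $|\EE e^{iuT}|\le\min(1,2/|u|)$. For $|\zeta|\ge2$, stationarity and Lemma \ref{two} thus bound the modulus of the inner double integral by
\[
\frac2{\sqrt{|\zeta|}}+2\int_0^1\PP\big(|v_h-v_0|\le|\zeta|^{-1/2}\big)dh\le\frac2{\sqrt{|\zeta|}}+c\int_0^1|\zeta|^{-\sqrt h/10}dh\le\frac c{\log^2|\zeta|}.
\]
As $|\hat f|\le|\hat\mu|$, Lemma \ref{en}(iii) shows that $\EE Z^2$ is bounded uniformly in $\ve$. Consequently, $\PP(Z>0)\ge(\EE Z)^2/\EE Z^2\ge p_0$ for some $p_0>0$ that does not depend on $\ve$.

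Let $E_\ve$ be the event that there are $t\in[0,1]$ and $x$ with $\operatorname{dist}(x,K)\le\ve$ such that
\[
U_t(y)\le U_t(x)-\tfrac12|y-x|^{2/3}\quad\text{for }|y-x|\le\eta.
\]
Since $1\le T\le2$, we have $\{Z>0\}\subseteq E_\ve$. By compactness and the continuity of $U$, the events $E_\ve$ decrease to $E_0$ as $\ve\downarrow0$. Hence $\PP(E_0)\ge p_0$. On $E_0$, the function $W(e^t,\cdot)$ has a strong peak in $K$ for some $t$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

Propositions \ref{approx} and \ref{peak} determine the sets that contain local maxima of the local times. What remains is to turn a local maximum into a global one.

\begin{proof}[Proof of Theorem \ref{main}]
The range $\cR$ is the union of the random compact sets $\cR_n=\bigcup_{1/n\le t\le n}\cV(t)$. By Choquet's capacitability theorem, applied to the hitting probabilities of $\cR_n$, a Borel set is polar if and only if all its compact subsets are. Likewise, a Borel set has zero capacity if and only if all its compact subsets do. So we assume that $K$ is compact.

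Suppose that $\Capa_\kappa(K)=0$. If $x\in\cV(t)$ with $t>0$, then $\ell=L(t,x)>0$, and $x$ is a weak peak of $W(\ell,\cdot)$ by Proposition \ref{approx}. Thus $K$ is polar by Proposition \ref{peak}(i).

Suppose next that $\Capa_\kappa(K)>0$. A measure of finite energy has no atoms, so by passing to a subset and using symmetry, we may assume $K\subset(0,\infty)$. By Proposition \ref{peak}(ii), with positive probability some $x\in K$ is a strong peak of $W(\ell,\cdot)$ for some $\ell>0$. The function $L(\cdot,x)$ increases continuously from $0$ to $\infty$, so $L(t,x)=\ell$ for some $t>0$. By Proposition \ref{approx}, $x$ is a local maximum of $L(t,\cdot)$.

Therefore we can find nonrandom rationals $0<a<a'<b'<b$ and an integer $m\ge1$ such that, with positive probability, there exist $t>0$ and $x\in K\cap[a',b']$ with
\begin{equation}\label{loc}
L(t,x)=\max_{[a,b]}L(t,\cdot)\ge\frac1m,\qquad\max_\RR L(t,\cdot)\le m.
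\end{equation}
Choose a smooth function $s:\RR\to\RR$ such that $s(y)=y$ on $[a',b']$, $1\le s'\le2m^2$ everywhere, and $s'(y)=2m^2$ whenever $s(y)\notin(a,b)$. Then $y_0:=s^{-1}(0)$ lies in $(0,a')$. Define a process $Y$ by
\[
Y_{\alpha(t)}=s^{-1}(B_t),\qquad\alpha(t)=\int_0^ts'(s^{-1}(B_u))^{-2}du.
\]
By It\^o's formula, $Y$ is a Brownian motion with the bounded drift $-s''/(2s')$, started from $y_0$. A change of variable shows that its occupation density at time $\alpha(t)$ is
\[
y\longmapsto L(t,s(y))/s'(y).
\]
Hence \eqref{loc} implies that $Y$ has the following property:
\begin{itemize}
\item[$(*)$] at some time, the local time attains its global maximum at a point of $K$, this maximum is at least $1/m$, and the local time is at most $1/(2m)$ on $(-\infty,y_0]$.
\end{itemize}
By Girsanov's theorem on a sufficiently long finite time interval, a standard Brownian motion started from $y_0$ also has property $(*)$ with positive probability.

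Finally, let $\tau$ be the hitting time of $y_0$ by $B$. By the first Ray--Knight theorem, $u\mapsto L(\tau,y_0-u)$ is a squared Bessel process started from $0$, of dimension $2$ on $[0,y_0]$ and of dimension $0$ afterwards. So $\max_\RR L(\tau,\cdot)\le1/(2m)$ with positive probability. By the strong Markov property, with positive probability this happens and $B_{\tau+\cdot}$ has property $(*)$. Since $L(\tau,\cdot)$ vanishes on $[y_0,\infty)$, the point of $K$ given by $(*)$ is then a most visited site of $B$. Thus $K$ is not polar.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(i) Suppose that a compact subset of $K$ carries a probability measure $\mu$ with $I_\kappa(\mu)<\infty$. Let $I_n(x)$ be the dyadic interval of length $2^{-n}$ containing $x$, and let $\rho_n(x)=2^n\mu(I_n(x))$. This is a martingale for Lebesgue measure, so the Cauchy--Schwarz and Doob inequalities give
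\[
\int\max_{n\le2^k}\rho_n\,d\mu=\int\rho_{2^k}\max_{n\le2^k}\rho_n\,dx\le2\int\rho_{2^k}^2\,dx\le2J_\mu(\ve_k).
\]
By Lemma \ref{en}(ii), $\sum_k4^{-k}\max_{n\le2^k}\rho_n<\infty$ $\mu$-almost everywhere. Hence $\mu(I_n(x))=o(\varphi_2(2^{-n}))$ for $\mu$-almost every $x$. Egorov's theorem and the mass distribution principle yield $\cH^{\varphi_2}(K)=\infty$. So (i) follows from Theorem \ref{main}.

(ii) By Frostman's lemma, $K$ carries a probability measure $\mu$ with $\sup_x\mu([x-r,x+r])=O(\varphi_\gamma(r))$. Then $J_\mu(\ve_k)=O(2^{\gamma k})$, and $I_\kappa(\mu)<\infty$ by Lemma \ref{en}(ii).

(iii) Let $l_n=2^{-n}(n+1)^{-\gamma}$. If $\gamma\ge2$, then $2^n\varphi_2(l_n)$ is bounded and (i) applies. For every $\gamma$, the natural measure on $K_\gamma$ gives mass $O(2^{-n})=O(\varphi_\gamma(r))$ to an interval of length $r\in[l_{n+1},l_n]$. So (ii) applies if $\gamma<2$.
\end{proof}

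\section{Size of the range--Proof of Theorem \ref{size}}\label{s6}

We test $\cR$ against independent random Cantor sets. For a kernel $g$, construct a compact set $Q_g\subseteq[0,1]$ as follows. Start with $[0,1]$. At step $n\ge1$, split each surviving closed interval into two halves, and keep each half independently with probability $g(2^{-n+1})/g(2^{-n})$. Let $Q_g$ be the set of points that lie in a surviving interval at every step. We use the following form of a theorem of Lyons \cite{ly}, see Pemantle and Peres \cite{pp} and Peres \cite{pe}: for every compact $K\subseteq[0,1]$,
\begin{equation}\label{lyons}
\PP(Q_g\cap K\ne\emptyset)>0\quad\Longleftrightarrow\quad\Capa_g(K)>0.
\end{equation}
This extends at once to countable unions of compact sets.

\begin{proof}[Proof of Theorem \ref{size}]
Let $B$, $Q_g$ and $Q_\kappa$ be independent. Almost surely the last two sets contain no dyadic rational, so $Q_g\cap Q_\kappa$ has the law of $Q_{g\kappa}$. Fix $j\in\mathbb Z$. Conditioning on one set at a time, we have
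\begin{align*}
\PP\big(\Capa_g(\cR\cap[j,j+1])>0\big)>0
&\iff\PP\big(\cR\cap(j+Q_g)\ne\emptyset\big)>0\\
&\iff\PP\big(\Capa_\kappa(Q_g)>0\big)>0\\
&\iff\PP(Q_g\cap Q_\kappa\ne\emptyset)>0\\
&\iff\Capa_{g\kappa}([0,1])>0.
\end{align*}
The second equivalence is Theorem \ref{main}, and the others come from \eqref{lyons}.

If \eqref{test} holds, then Lebesgue measure on $[0,1]$ has finite $g\kappa$-energy. Conversely, by Lemma \ref{en}(i), every probability measure $\mu$ on $[0,1]$ satisfies $J_\mu(r)\ge1/5$ for $r\le1$, so $I_{g\kappa}(\mu)\ge\frac15\int_0^1g(r)\kappa(r)dr$. Thus the conditions above are equivalent to \eqref{test}. It follows that $q:=\PP(\Capa_g(\cR)>0)$ is positive if \eqref{test} holds and zero otherwise.

It remains to show that $q\in\{0,1\}$. By Lemma \ref{en}(i), for $\lambda\ge1$ and compactly supported $\mu$,
\[
I_g(\mu)\le\iint g(|x-y|/\lambda)\mu(dx)\mu(dy)\le5\lambda I_g(\mu).
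\]
So the positivity of $\Capa_g$ is invariant under dilations. By Brownian scaling, the probability that $\bigcup_{0<s\le t}\cV(s)$ has positive $g$-capacity does not depend on $t$. Letting $t\to\infty$, we see that it equals $q$. Letting $t\to0$ and applying Blumenthal's zero--one law, we get $q\in\{0,1\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The kernel $g_\alpha(r)=\log^\alpha(2+1/r)$ satisfies \eqref{test} if and only if $\alpha<2$. If $\alpha<\alpha'<2$, then almost surely $\cR$ carries a probability measure of finite $g_{\alpha'}$-energy. Restrict it to a set of positive mass on which its potential is bounded. The restriction gives mass $O(\psi_{\alpha'}(r))$ to intervals of length $r$, so $\cH^{\psi_\alpha}(\cR)=\infty$ by the mass distribution principle.

If $\alpha>2$ and $\cH^{\psi_\alpha}(\cR)>0$, then Frostman's lemma, applied to one of the compact sets $\cR_n$, provides a probability measure on $\cR$ of finite $g_2$-energy. By Theorem \ref{size}, this has probability zero. The remaining assertions follow at once.
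\end{proof}

\end{document}
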